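\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{propo}{Proposition}[section]
\newtheorem{proposition}[propo]{Proposition}
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{theorem}[propo]{Theorem}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title[Ideals of group algebras of isotropic simple groups]
{The ideals of cross-characteristic group algebras\\ of isotropic
simple groups over infinite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the simple group attached to an isotropic simple algebraic
group over an infinite field $K$. We prove that the augmentation ideal
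is the only nonzero proper ideal of $\FF G$ exactly when the fields
$\FF$ and $K$ have different characteristics. We also prove that the
nonzero ideals of $\FF PSL_n(\cO)$ have finite codimension for every
field $\FF$ and every subring $\cO\neq\ZZ$ of $\QQ$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an infinite simple group and $\FF$ a field. The group algebra
$\FF G$ has three obvious two-sided ideals: $0$, the augmentation ideal
$\omega(G)$, and $\FF G$. The problem of deciding when there are no
others goes back to Kaplansky (see~\cite{BHPS,Z}). Algebraically closed
groups and P.~Hall's universal groups have this property~\cite{BHPS},
and much of the later work, surveyed in~\cite{Z}, concerns locally
finite groups.

Suppose that $G$ is of Lie type over an infinite algebraic extension $K$
of a finite field. If $\FF$ has characteristic zero, Gluck's character
bounds~\cite{Gl} imply that there are no further ideals. For arbitrary
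$\FF$, Hartley and Zalesskii~\cite{HZ} showed that every nontrivial
permutation module is faithful for $\FF G$. As far as we know, the
problem has remained open for these groups in positive cross
characteristic. The same is true of the cross-characteristic problem
over fields such as $K=\QQ$, $\RR$, or $\FF_q(t)$, where $G$ is not a
union of finite groups. Here we solve it for all isotropic simple
algebraic groups over all infinite fields.

Our starting point is the method used by Hall and Nguyen~\cite{HN},
following Liebeck~\cite{L}, to find the minimal submodules of rank~$3$
permutation modules. They take an arbitrary vector of a submodule and sum
it over unipotent subgroups whose orders are invertible in $\FF$. This
collapses a large regular orbit and leaves a vector of known shape. The
ideals of $\FF G$ are the submodules of the permutation module for
$G\times G$ acting on $G$, and a product of two opposite unipotent
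radicals acts freely on the big cell. When $K$ has positive
characteristic, we collapse its orbits by summation and then undo the
summation with a torus (Lemma~\ref{projection}). Related arguments for
flag varieties appear in the work of Chen and Dong~\cite{CD} and of
Putman and Snowden~\cite{PS}. When $K$ has characteristic zero there are
no finite unipotent subgroups to sum over. We then isolate a single term
by playing the contraction of one radical against the noetherian
property of a lattice in the other (Lemma~\ref{isolate}).

For an adjoint, absolutely simple, isotropic algebraic group $\bG$ over
an infinite field $K$, let $\bG(K)^+$ be the subgroup generated by the
$K$-points of the unipotent radicals of its parabolic $K$-subgroups. This
group is simple by Tits' theorem~\cite{T}. Examples are the Chevalley and
Steinberg groups over $K$, such as $PSL_n(K)$ and $E_8(K)$, and the
simple groups of isotropic quadratic and hermitian forms.

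\begin{theorem}\label{main}
Let $\bG$ be an adjoint, absolutely simple, isotropic algebraic group over
an infinite field $K$ of characteristic $p\geq0$, and let $G=\bG(K)^+$.
Let $\FF$ be a field of characteristic $\ell\geq0$.
\begin{enumerate}
\item[(i)] If $\ell\neq p$, then $0$, $\omega(G)$, and $\FF G$ are the
only ideals of $\FF G$.
\item[(ii)] If $\ell=p$, then $\FF G$ has further ideals. When
$\ell=p=0$, every nonzero ideal contains a power of $z-1$ for each
element $z$ of the root subgroup of the highest relative root.
\end{enumerate}
\end{theorem}

Part~(i) says that in every nontrivial cross-characteristic
representation, of any dimension, the elements of $G$ act as linearly
independent operators. The argument in characteristic zero also gives an
analogue for ideals of the normal subgroup theorem for some $S$-arithmetic
groups. For background on group algebras with the following property,
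see~\cite{GMR}.

\begin{theorem}\label{arith}
Let $n\geq2$, let $\cO\neq\ZZ$ be a subring of $\QQ$, and let $\FF$ be
any field. Then every nonzero ideal of $\FF PSL_n(\cO)$ has finite
codimension.
\end{theorem}

We do not treat anisotropic groups, the Suzuki and Ree groups, or
$PSL_n(\ZZ)$, and in general we do not list the ideals when $\ell=p$.

Section~2 fixes a parabolic subgroup and reduces Theorem~\ref{main} to a
statement about one abelian subgroup. That statement is proved for $p>0$
in~\S3 and for $p=0$ in~\S4, and each of these sections closes with the
corresponding case of Theorem~\ref{main}. Theorem~\ref{arith} is proved
in~\S5.

\medskip

\textbf{Notation}: Ideals are two-sided unless stated otherwise. Algebraic
groups are written in boldface, and $\overline K$ is an algebraic closure
of $K$. For a finite subgroup $H$, we write $[H]$ for the sum of its
elements in the group algebra.

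\section{Preliminaries on isotropic groups}

Let $\bG$, $G$, and $\FF$ be as in Theorem~\ref{main}. We first recall
the structure theory that we need from~\cite{BT}.

Let $\alpha$ be the highest root of the relative root system of $\bG$, and
let $\lambda$ be its coroot. By~\cite[Th\'eor\`eme~7.2]{BT}, there is a
$K$-homomorphism $SL_2\to\bG$ which sends
$\operatorname{diag}(s,s^{-1})$ to $\lambda(s)$ and sends the two
unitriangular subgroups into the root subgroups of $\pm\alpha$. In
particular $\lambda(s)\in G$ for $s\in K^\times$. Put
$$g^{(s)}=\lambda(s)\,g\,\lambda(s)^{-1},$$
and extend this notation linearly to $\FF G$. Every ideal is stable under
these maps.

The weights of $\lambda$ grade the Lie algebra of $\bG$ as
$$\fg=\fg_{-2}\oplus\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\fg_2,$$
where $\fg_2\neq0$ is the root space of $\alpha$. Let $\bL$ be the
centralizer of $\lambda$, which is connected. Let $\bU$ and $\bU^-$ be the
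unipotent radicals of the two opposite parabolic subgroups defined by
$\lambda$, with Lie algebras $\fg_1\oplus\fg_2$ and
$\fg_{-1}\oplus\fg_{-2}$. Write $U=\bU(K)$, $U^-=\bU^-(K)$, and
$L=G\cap\bL(K)$, and let $Z\leq U$ be the group of $K$-points of the root
subgroup of $\alpha$. The following facts are standard.
\begin{enumerate}
\item[(a)] Multiplication maps $\bU^-\times\bL\times\bU$ isomorphically
onto an open subset of $\bG$, the \emph{big cell}. An element of $G$ in
the big cell is uniquely of the form $vlu$ with $v\in U^-$, $l\in L$, and
$u\in U$.
\item[(b)] The subgroup $Z$ is central in $U$. There are group
isomorphisms $e:\fg_2\to Z$ and $\fg_1\to U/Z$ under which conjugation by
$l\in L$ corresponds to $\Ad(l)$. The same holds for $U^-$, with negative
weights.
\item[(c)] The operator $\Ad(g)-1$ raises weights if $g\in U$, raises them
by at least $2$ if $g\in Z$, and lowers them if $g\in U^-$.
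\item[(d)] The group $G$ is Zariski dense in $\bG$, and so, by~(a), $L$ is
Zariski dense in $\bL$. The abstract group $\bG(\overline K)$ is simple.
\end{enumerate}

The first lemma moves the support of an element of a group algebra into
general position.

\begin{lemma}\label{general}
Let $\Gamma\leq\bG(K)$ be Zariski dense, let $g_1,\dots,g_m\in\Gamma$ be
distinct, and let $\xi$ be a nonzero linear form on $\fg_2$. There are
$x,y\in\Gamma$ such that every $xg_iy$ lies in the big cell, say
$xg_iy=v_il_iu_i$, and such that for all $i\geq2$
$$u_i\neq u_1\quad\text{and}\quad
\xi\circ\Ad(l_i)\neq\xi\circ\Ad(l_1)\ \text{ on }\fg_2.$$
\end{lemma}

\begin{proof}
Since $\Gamma\times\Gamma$ is dense in the irreducible variety
$\bG\times\bG$, it suffices to show that each requirement follows from
nonempty open conditions on $(x,y)$. This is clear for membership in the
big cell.

If $u_i=u_1$, then $xg_ig_1^{-1}x^{-1}\in\bU^-\bL$. This fails on a
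nonempty open set of $x$, because by~(d) the conjugates of $\bU^-\bL$ have
no common $\overline K$-point other than $1$.

Extend $\xi$ by zero on the other weight spaces, choose $X\in\fg_2$ with
$\xi(X)\neq0$, and consider the regular function $f(g)=\xi(\Ad(g)X)$ on
$\bG$. By~(c) we have $f(vlu)=\xi(\Ad(l)X)$. The set
$$\{h\in\bG(\overline K)\mid f(xhy)=f(xy)
\text{ for all }x,y\in\bG(\overline K)\}$$
is a normal subgroup. It is proper, since $f(\lambda(s))=s^2f(1)$, so it
is trivial. In particular it does not contain $g_1^{-1}g_i$. Hence
$f(xg_iy)\neq f(xg_1y)$ on a nonempty open set.
\end{proof}

Let $\fa$ be an ideal of the commutative algebra $\FF Z$. By a
\emph{point} of $\fa$ we mean an $\FF$-algebra homomorphism $\chi$ from
$\FF Z$ to a field with $\chi(\fa)=0$. We abbreviate $\chi(e(X))$ to
$\chi(X)$. Let $\fg_\chi$ be the largest $K$-subspace of $\fg_2$ on which
$\chi$ takes only the value $1$. The point $\chi$ is \emph{trivial} if
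$\fg_\chi=\fg_2$.

\begin{lemma}\label{reduction}
Let $I$ be an ideal of $\FF G$ such that every point of $I\cap\FF Z$ is
trivial. Then $I$ contains a power of $z-1$ for each $z\in Z$. If moreover
$\ell\neq p$, then $I=\omega(G)$ or $I=\FF G$.
\end{lemma}

\begin{proof}
Every prime ideal of $\FF Z$ containing $I\cap\FF Z$ is the kernel of a
point, so it contains $z-1$. This gives the first assertion.

Suppose that $\ell\neq p$, and take $z\neq1$. If $p>0$, then $z^p=1$ and
the polynomial $t^p-1$ is separable over $\FF$, so $z-1\in I$. If $p=0$,
then $\ell>0$ and $z^{\ell^k}-1=(z-1)^{\ell^k}\in I$ for large $k$, while
$z^{\ell^k}\neq1$. In both cases the normal subgroup
$\{g\in G\mid g-1\in I\}$ is nontrivial. It therefore equals $G$, and $I$
contains the maximal ideal $\omega(G)$.
\end{proof}

The necessity of the condition $\ell\neq p$ is easy.

\begin{lemma}\label{equal}
If $\ell=p$, then $\FF G$ has a nonzero ideal not containing $\omega(G)$.
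\end{lemma}

\begin{proof}
Choose a field $\Omega$ containing both $\FF$ and $K$, and let $I$ be the
annihilator in $\FF G$ of $\fg\otimes_K\Omega$. As $G$ acts nontrivially,
$I$ does not contain $\omega(G)$. By~(c), $I$ contains
$(z_1-1)(z_2-1)(z_3-1)$ for all $z_1,z_2,z_3\in Z$. Since $Z$ is an
infinite abelian group, we can choose the $z_i$ so that their eight
subproducts are distinct, and then this element is nonzero.
\end{proof}

\section{The groups over fields of positive characteristic}

In this section $p>0$ and $\ell\neq p$. By~(b), the groups $U$ and $U^-$
are locally finite $p$-groups.

\begin{proposition}\label{mainp}
If $I$ is a nonzero ideal of $\FF G$, then every point of $I\cap\FF Z$ is
trivial.
\end{proposition}

The proof uses three lemmas. The first is a special case of a result of
Putman and Snowden~\cite{PS} on torus-stable left ideals, and the use of
the Chevalley--Warning theorem is theirs. We include the short proof.

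\begin{lemma}\label{unit}
Let $N$ be $U$ or $U^-$, and let $\fa$ be a left or right ideal of $\FF N$
such that $\fa^{(s)}=\fa$ for all $s\in K^\times$. If $[H]\in\fa$ for some
finite subgroup $H\leq N$, then $\fa=\FF N$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $N=U$ and that $\fa$ is a left ideal.

We first prove the same statement with $N$ replaced by one of the abelian
groups $W=U/Z$ and $W=Z$. We identify $W$ with $\fg_j$, where $j=1$ or
$2$, so that $\lambda(s)$ acts as multiplication by $s^j$. Suppose that a
proper stable ideal of $\FF W$ contains $[H]$. It is killed by a
homomorphism $\chi$ to a field. The group $\chi(W)$ has order $1$ or $p$,
so there is an additive map $f:W\to\ZZ/p$ whose kernel is the kernel of
$\chi$ on $W$. Choose a finite additive subgroup $E\leq K$ of dimension
greater than $2|H|$ over $\ZZ/p$. For each $h\in H$, the function
$s\mapsto f(s^jh)$ on $E$ is given by a form of degree $j$ in the
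coordinates of $s$. By the Chevalley--Warning theorem these $|H|$ forms
have a common zero $s\neq0$. Then $\chi([H]^{(s)})=|H|\neq0$, a
contradiction.

Now return to $U$. The image of $\fa$ in $\FF[U/Z]$ contains
$|H\cap Z|\,[HZ/Z]$, so it is all of $\FF[U/Z]$. Thus $\fa$ contains an
element $1+\sum_k(z_k-1)b_k$ with $z_k\in Z$ and $b_k\in\FF U$. Let $J$ be
the finite group generated by the $z_k$. Multiplying on the left by $[J]$
gives $[J]\in\fa$. The abelian case, applied to $\fa\cap\FF Z$, now shows
that $1\in\fa$.
\end{proof}

The next lemma is our version of the summation argument in~\cite{HN}.

\begin{lemma}\label{projection}
Suppose that an ideal $I$ of $\FF G$ contains
$a=\sum_{i=1}^ma_iv_il_iu_i$, where $a_i\in\FF$, $v_i\in U^-$, $l_i\in L$,
and $u_i\in U$. Then $I$ contains $\tau=\sum_{i=1}^ma_il_i$.
\end{lemma}

\begin{proof}
Let $H^-$ and $H$ be the finite groups generated by the $v_i$ and by the
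$u_i$, respectively. Then
\begin{equation}\label{sum}
[H^-]\,\tau\,[H]=[H^-]\,a\,[H]\in I.
\end{equation}
Put
$$\fa=\{b\in\FF U^-\mid b\tau[J]\in I
\text{ for some finite subgroup }J\leq U\}.$$
If $J\leq J'$, then $[J']\in[J]\,\FF U$. As $U$ is locally finite, it
follows that $\fa$ is closed under addition, and hence is a left ideal.
Since $\tau^{(s)}=\tau$, we have $\fa^{(s)}=\fa$ for all $s$. Also
$[H^-]\in\fa$ by~(\ref{sum}). So $1\in\fa$ by Lemma~\ref{unit}, which
means that $\tau[J]\in I$ for some finite $J\leq U$.

The set $\{b\in\FF U\mid\tau b\in I\}$ is therefore a stable right ideal
containing $[J]$. A second application of Lemma~\ref{unit} gives
$\tau\in I$.
\end{proof}

The last step is the usual shortening of an element by commutators, as in
the intersection theorems of~\cite{Pa}.

\begin{lemma}\label{commutator}
Suppose that an ideal $I$ of $\FF G$ contains $\sum_{i=1}^ma_il_i$, where
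$a_i\in\FF$, $a_1\neq0$, and $l_i\in L$. If $\chi$ is a point of
$I\cap\FF Z$, then
$$(\Ad(l_1)-\Ad(l_i))\,\fg_2\subseteq\fg_\chi
\quad\text{for some }i\geq2.$$
\end{lemma}

\begin{proof}
If $b=\sum_{i\leq k}b_il_i\in I$ with $b_i\in\FF Z$, and if $X\in\fg_2$,
then $I$ contains
$$b\,e(X)-e(\Ad(l_k)X)\,b
=\sum_{i<k}b_i\big(e(\Ad(l_i)X)-e(\Ad(l_k)X)\big)l_i.$$
Apply this for $k=m,\dots,2$ in turn, with arbitrary vectors $X_k$, and
cancel the unit $a_1l_1$. We obtain
$$\prod_{k=2}^m\big(e(\Ad(l_1)X_k)-e(\Ad(l_k)X_k)\big)\in I\cap\FF Z.$$
If none of the subspaces $(\Ad(l_1)-\Ad(l_k))\fg_2$ lay in $\fg_\chi$, we
could choose each $X_k$ so that $\chi$ does not vanish on the $k$th
factor. Then $\chi$ would not vanish on the product, a contradiction.
\end{proof}

\textbf{Proof of Proposition~\ref{mainp}}. Suppose that $\chi$ is a
nontrivial point of $I\cap\FF Z$. Choose a nonzero linear form $\xi$ on
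$\fg_2$ which vanishes on $\fg_\chi$. Take
$a=\sum_{i=1}^ma_ig_i\in I$ with $m\geq1$, the $g_i$ distinct, and all
$a_i\neq0$. Let $x,y\in G$ be as in Lemma~\ref{general}, and write
$xg_iy=v_il_iu_i$. Lemma~\ref{projection}, applied to $xay$, shows that
$\sum a_il_i\in I$. By Lemma~\ref{commutator},
$\xi\circ\Ad(l_i)=\xi\circ\Ad(l_1)$ on $\fg_2$ for some $i\geq2$. This
contradicts the choice of $x$ and $y$.\hfill$\Box$

\medskip

\textbf{Proof of Theorem~\ref{main} when $p>0$}. Part~(i) follows from
Proposition~\ref{mainp} and Lemma~\ref{reduction}. Part~(ii) is
Lemma~\ref{equal}.\hfill$\Box$

\section{The groups over fields of characteristic zero}

In this section $p=0$, and $\FF$ has any characteristic. The exponential
map is a bijection from $\fg_1\oplus\fg_2$ to $U$, with
\begin{equation}\label{BCH}
\exp X\,\exp Y=\exp\big(X+Y+\tfrac12[X,Y]\big),
\end{equation}
and similarly for $U^-$. In particular $U$ and $U^-$ are torsion-free
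nilpotent groups.

\begin{proposition}\label{main0}
If $I$ is a nonzero ideal of $\FF G$, then every point of $I\cap\FF Z$ is
trivial.
\end{proposition}

We use two classical facts about group rings (see~\cite{Ha,Pa}). The group
ring of a finitely generated nilpotent group over a division ring is
noetherian. The group algebra of a torsion-free nilpotent group is a left
and right Ore domain. The following lemma takes the place of summation
over finite subgroups.

\begin{lemma}\label{isolate}
Let $\Gamma$ be a group with torsion-free nilpotent subgroups $A$ and $B$,
where $A$ is finitely generated. Let $g_1,\dots,g_m\in\Gamma$ and
$a_1,\dots,a_m\in\FF^\times$, where $m\geq1$. Suppose that an ideal $I$ of
$\FF\Gamma$ contains elements
$$\sum_{i=1}^ma_i\,x_{i,t}\,g_i\,y_{i,t},\qquad
x_{i,t}\in A,\quad y_{i,t}\in B,$$
indexed by $t$ in a set $T$. Suppose also that for each finitely generated
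subgroup $B_0\leq B$ there is $t\in T$ with
$y_{i,t}y_{1,t}^{-1}\notin B_0$ for all $i\geq2$. Then $I\cap\FF B\neq0$.
\end{lemma}

\begin{proof}
Let $D$ be the division ring of fractions of $\FF B$. With formal symbols
$\epsilon_1,\dots,\epsilon_m$, form the $(\FF A,D)$-bimodule
$$M=\bigoplus_{i=1}^m\FF A\otimes_\FF\epsilon_i\otimes_\FF D,$$
and put $r_t=\sum_ia_i\,x_{i,t}\otimes\epsilon_i\otimes y_{i,t}\in M$. As a
left module over the group ring $D^{\mathrm{op}}A$, the bimodule $M$ is
free of rank $m$, so it is noetherian. Hence the subbimodule generated by
all the $r_t$ is generated by those with $t$ in a finite set $T_0$.

Let $B_0$ be generated by the $y_{i,t}$ with $t\in T_0$, and let
$D_0\subseteq D$ be the division ring of fractions of $\FF B_0$. Choose
$t$ for $B_0$ as in the hypothesis. We can write
\begin{equation}\label{depend}
r_t\,y_{1,t}^{-1}=\sum_kc_k\,r_{t_k}\,d_k
\qquad(c_k\in\FF A,\ t_k\in T_0,\ d_k\in D).
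\end{equation}
Representatives of the distinct cosets $B_0y$ in $B$ are left linearly
independent over $D_0$, as one sees by clearing denominators on the left.
Take a set of representatives containing $1$ and extend it to a left
$D_0$-basis of $D$. The coefficient of $1$ is then a left $D_0$-linear map
$\pi:D\to D_0$ such that $\pi(1)=1$ and $\pi(y)=0$ for all
$y\in B\setminus B_0$.

Apply $\pi$ to the last tensor factor in~(\ref{depend}). On the left only
the term with $i=1$ survives. On the right all the $y_{i,t_k}$ lie in
$D_0$. Therefore
$$a_1\,x_{1,t}\otimes\epsilon_1\otimes1=\sum_kc_k\,r_{t_k}\,\pi(d_k).$$
Choose $0\neq b\in\FF B_0$ with $\pi(d_k)b\in\FF B_0$ for all $k$, and
multiply on the right by $b$. The result is an identity in
$\bigoplus_i\FF A\otimes\epsilon_i\otimes\FF B$. Map this bimodule to
$\FF\Gamma$ by $x\otimes\epsilon_i\otimes y\mapsto xg_iy$. Each $r_{t_k}$
is sent into $I$, so $a_1x_{1,t}g_1b\in I$. Hence $b\in I$.
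\end{proof}

The torus $\lambda$ supplies the hypotheses of Lemma~\ref{isolate}.

\begin{lemma}\label{scaling}
Let $t$ run through the positive integers.
\begin{enumerate}
\item[(i)] For $v\in U^-$, all the elements $v^{(1/t)}$ lie in one finitely
generated subgroup of $U^-$.
\item[(ii)] If $1\neq u\in U$ and $B_0\leq U$ is finitely generated, then
$u^{(1/t)}\in B_0$ for only finitely many $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $v=\exp X\exp Y$ with $X\in\fg_{-1}$ and $Y\in\fg_{-2}$. Then
$v^{(1/t)}=(\exp X)^t(\exp Y)^{t^2}$.

(ii) Let $X_1,\dots,X_r$ be the logarithms of generators of $B_0$.
By~(\ref{BCH}), $\log B_0$ lies in the additive group $\Lambda$ generated
by the $X_j$ and the $\frac12[X_j,X_k]$. Write $\log u=X+Y$ with
$X\in\fg_1$ and $Y\in\fg_2$, and fix a $\QQ$-basis of the rational span of
$\Lambda$, $X$, and $Y$. In this basis the elements of $\Lambda$ have
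bounded denominators. The vectors $\log u^{(1/t)}=X/t+Y/t^2$ are nonzero
and their coordinates tend to $0$, so they lie outside $\Lambda$ for
large~$t$.
\end{proof}

Part~(i) of the next lemma is a case of Zalesskii's intersection theorem
for nilpotent groups (see~\cite{Pa}), and part~(ii) is well known.

\begin{lemma}\label{center}
The following statements hold.
\begin{enumerate}
\item[(i)] If $B\leq U$ is Zariski dense in $\bU$, then every nonzero ideal
of $\FF B$ has nonzero intersection with $\FF[B\cap Z]$.
\item[(ii)] The only $L$-stable subspaces of $\fg_2$ are $0$ and $\fg_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The homomorphism $SL_2\to\bG$ of~\S2 provides $Y\in\fg_{-2}$ such that
$\operatorname{ad}Y:\fg_1\to\fg_{-1}$ is bijective. If $\kappa$ is the
Killing form, then $\kappa(Y,[X,X'])=\kappa([Y,X],X')$ is a nondegenerate
form on $\fg_1$. So no element of $U\setminus Z$ centralizes $\bU$, and by
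density none centralizes $B$.

Take a nonzero element $b=\sum_{i=1}^rb_iw_i$ of the ideal, with
$0\neq b_i\in\FF[B\cap Z]$, with the $w_i\in B$ distinct modulo $Z$, and
with $r$ minimal. We may assume that $w_1=1$. Suppose that $r>1$, and
choose $u\in B$ not commuting with $w_2$. The commutators
$z_i=uw_iu^{-1}w_i^{-1}$ lie in $B\cap Z$, and
$$ubu^{-1}-b=\sum_{i=2}^rb_i(z_i-1)w_i.$$
This is nonzero because $\FF Z$ is a domain, contrary to the minimality
of~$r$. So $r=1$.

(ii) An $L$-stable subspace $V\subseteq\fg_2$ is $\fg_0$-stable by~(d), and
it is killed by $\fg_1\oplus\fg_2$. By the Poincar\'e--Birkhoff--Witt
theorem, the ideal of $\fg$ generated by $V$ meets $\fg_2$ exactly in $V$.
As $\fg$ is simple, $V=0$ or $V=\fg_2$.
\end{proof}

Ideals in the group algebra of a field which are stable under all scalar
multiplications were studied in~\cite{BE,PZ}. Here only multiplication by
squares is available, and we deal with it by van der Corput differencing.

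\begin{lemma}\label{squares}
Let $\Omega$ be a field and let $\psi_1,\dots,\psi_r$ be distinct
characters $(K,+)\to\Omega^\times$. Then the functions
$s\mapsto\psi_j(s^2)$ on $K^\times$ are linearly independent over $\Omega$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the space of functions $K\to\Omega$ spanned by the
characters, which form a basis of it. A nonzero element of $\mathcal E$
cannot have finite support, because its translates span a space of finite
dimension. We show more generally that, for distinct characters $\psi_j$
and $r\geq1$, there is no relation
\begin{equation}\label{phase}
\sum_{j=1}^r\psi_j(s^2)E_j(s)=0\quad\text{for all but finitely many }s
\end{equation}
with all $E_j\in\mathcal E$ nonzero. Otherwise choose one with $r$ minimal
and, subject to this, with as few characters as possible occurring in
$E_r$. Then $r>1$. Dividing by $\psi_r(s^2)$, we may assume that
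$\psi_r=1$, and hence that $\psi_j\neq1$ for $j<r$.

Let $\eta$ be a character occurring in $E_r$, and let $h\in K$. Replace $s$
by $s+h$ in~(\ref{phase}) and subtract $\eta(h)$ times~(\ref{phase}). We
get a relation of the same form, with $E_j$ replaced by
$$E_j'(s)=\psi_j(h^2)\,\psi_j(2hs)\,E_j(s+h)-\eta(h)E_j(s).$$
The characters occurring in $E_r'$ are among those of $E_r$, and $\eta$ is
not one of them. For $j<r$, the characters $s\mapsto\psi_j(2hs)$ are
distinct for distinct $h$. Thus, for all but finitely many $h$, the two
terms of $E_j'$ have no character in common, and $E_j'\neq0$. Choosing $h$
in this way for all $j<r$ contradicts minimality, whether or not $E_r'=0$.
\end{proof}

\textbf{Proof of Proposition~\ref{main0}}. By Lemma~\ref{general}, $I$
contains an element $a=\sum_{i=1}^ma_iv_il_iu_i$ with $m\geq1$, all
$a_i\neq0$, and $u_i\neq u_1$ for $i\geq2$. For each positive integer $t$
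it also contains
$$a^{(1/t)}=\sum_{i=1}^ma_i\,v_i^{(1/t)}\,l_i\,u_i^{(1/t)}.$$
By Lemma~\ref{scaling}(i), all the $v_i^{(1/t)}$ lie in a finitely
generated subgroup $A\leq U^-$. By Lemma~\ref{scaling}(ii), for $i\geq2$
the elements
$$u_i^{(1/t)}\big(u_1^{(1/t)}\big)^{-1}=(u_iu_1^{-1})^{(1/t)}$$
eventually leave any given finitely generated subgroup of $U$. So
Lemma~\ref{isolate} gives $I\cap\FF U\neq0$. By Lemma~\ref{center}(i), $I$
then contains a nonzero element $\sum_{j=1}^rb_je(X_j)$, where the
$X_j\in\fg_2$ are distinct and the $b_j\in\FF$ are nonzero.

Let $\chi$ be a point of $I\cap\FF Z$. Conjugating by $\lambda(s)l$, we
find that
$$\sum_{j=1}^rb_j\,\chi\big(s^2\Ad(l)X_j\big)=0
\qquad(s\in K^\times,\ l\in L).$$
By Lemma~\ref{squares}, for each $l$ two of the characters
$c\mapsto\chi(c\Ad(l)X_j)$ of $K$ coincide. In other words,
$$\Ad(l)(X_j-X_k)\in\fg_\chi\quad\text{for some }j\neq k.$$
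For fixed $j$ and $k$ this is a Zariski closed condition on $l$. Since $L$
is dense in the irreducible variety $\bL$, a single pair $j\neq k$ works
for all $l\in L$. Thus $\fg_\chi$ contains a nonzero $L$-stable subspace,
and $\fg_\chi=\fg_2$ by Lemma~\ref{center}(ii).\hfill$\Box$

\medskip

\textbf{Proof of Theorem~\ref{main} when $p=0$}. Proposition~\ref{main0}
and Lemma~\ref{reduction} give part~(i) and the second assertion of
part~(ii). The first assertion of part~(ii) is
Lemma~\ref{equal}.\hfill$\Box$

\section{The groups $PSL_n(\cO)$}

Let $\cO\neq\ZZ$ be a subring of $\QQ$. The denominator of any element of
$\cO$, written in lowest terms, is a unit of $\cO$. In particular we can
fix an integer $q>1$ which is a unit of $\cO$.

We use the notation of~\S2 with $K=\QQ$, $\bG=PGL_n$, and
$\lambda(s)=\operatorname{diag}(s,1,\dots,1,s^{-1})$, and we identify
unitriangular matrices with their images in $\bG$. The group
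$\Gamma=PSL_n(\cO)$ is Zariski dense in $\bG$ and contains $\lambda(s)$ for
every unit $s$ of $\cO$. For an additive subgroup $C\leq\cO$, let
$E_{ij}(C)$ be the group of elementary matrices with $(i,j)$-entry in $C$.
Let $B$ be the group of matrices in $U$ with entries in $\cO$. Then $B$ is
Zariski dense in $\bU$, and $B\cap Z=E_{1n}(\cO)$.

\begin{proposition}\label{mainO}
If $I$ is a nonzero ideal of $\FF\Gamma$, then the image of
$\FF E_{1n}(\cO)$ in $\FF\Gamma/I$ has finite dimension.
\end{proposition}

\begin{proof}
By Lemma~\ref{general}, $I$ contains an element $a=\sum_{i=1}^ma_ig_i$
with $m\geq1$ and all $a_i\neq0$, where $g_i=v_il_iu_i\in\Gamma$ and
$u_i\neq u_1$ for $i\geq2$. The factors $v_i$, $l_i$, $u_i$ are rational
but need not lie in $\Gamma$. Put
$$x_{i,t}=v_i^{(1/t)}v_i^{-1}\quad\text{and}\quad
y_{i,t}=u_i^{-1}u_i^{(1/t)}.$$
The entries of these matrices are polynomials in $t$ or in $1/t$ with
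rational coefficients, and both matrices are the identity when $t=1$.
Choose a positive integer $N$ prime to $q$ such that all these
coefficients lie in $N^{-1}\cO$. Let $T$ be the infinite set of powers
$t=q^k$, $k\geq0$, with $t\equiv1\pmod N$. For $t\in T$ the matrices
$x_{i,t}$ and $y_{i,t}$ have entries in $\cO$, and
$$a^{(1/t)}=\sum_{i=1}^ma_i\,x_{i,t}\,g_i\,y_{i,t}\in I.$$

By Lemma~\ref{scaling}(i), the $x_{i,t}$ with $t\in T$ lie in a finitely
generated nilpotent group, so the subgroup $A\leq\Gamma$ which they
generate is finitely generated. Let $B_0\leq B$ be finitely generated and
let $i\geq2$. If
$$y_{i,t}y_{1,t}^{-1}=u_i^{-1}(u_iu_1^{-1})^{(1/t)}u_1$$
lies in $B_0$, then $(u_iu_1^{-1})^{(1/t)}\in\langle B_0,u_1,u_i\rangle$.
By Lemma~\ref{scaling}(ii) this happens for only finitely many $t$. So
Lemmas~\ref{isolate} and~\ref{center}(i) give
$I\cap\FF E_{1n}(\cO)\neq0$.

For a positive integer $c$ which is a unit of $\cO$, let $R_c$ be the image
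of $\FF E_{1n}(c^{-2}\ZZ)$ in $\FF\Gamma/I$. The subgroups $c^{-2}\ZZ$ form
a directed family with union $\cO$. So some $R_c$ is a proper quotient of a
Laurent polynomial ring in one variable, and has finite dimension.
Conjugation by $\lambda(c)$ maps $R_c$ onto $R_1$, so all the $R_c$ have
the same dimension. Since $R_1\subseteq R_c$, they all equal $R_1$, which
is therefore the image of $\FF E_{1n}(\cO)$.
\end{proof}

\textbf{Proof of Theorem~\ref{arith}}. Morgan, Rapinchuk, and
Sury~\cite{MRS} proved that, over a ring of $S$-integers of a number field
with infinitely many units, every matrix in $SL_2$ is a product of at most
$9$ elementary matrices. The ring $\cO$ is a directed union of such rings
$\ZZ[1/c]$. These have stable rank at most $2$, so the usual reduction from
$SL_n$ to $SL_2$ uses a number of elementary operations depending only on
$n$. Hence there is an integer $k$ such that every element of $\Gamma$ is a
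product of $k$ elementary matrices over $\cO$.

Let $I$ be a nonzero ideal of $\FF\Gamma$. Each $E_{ij}(\cO)$ is conjugate
in $\Gamma$ to $E_{1n}(\cO)$. By Proposition~\ref{mainO}, the images of all
the elementary matrices span a subspace $V$ of $\FF\Gamma/I$ of finite
dimension. The products of $k$ elements of $V$ span $\FF\Gamma/I$, so
$\dim\FF\Gamma/I\leq(\dim V)^k$.\hfill$\Box$

\end{document}
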